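\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\S{{\mathbb S}}
\def\tV{{\widetilde V}}
\def\cK{{\mathcal K}}
\def\cJ{{\mathcal J}}
\def\Sq{\mathop{\rm Sq}\nolimits}
\def\map{\mathop{\rm map}\nolimits}

\begin{document}
\title{Unavoidable multiple points of parallelizable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed parallelizable $n$-manifold immerses in $\R^{n+1}$. We show that
its multiple points may nevertheless be impossible to remove until the
codimension is proportional to~$n$. For $n=2^s+1$, $s\geq3$, we construct a
closed parallelizable $n$-manifold with no topological embedding in
$\R^{(3n-7)/2}$. Hence the conjectural embedding dimension $3n/2$ for such
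manifolds cannot be improved by more than an additive constant. For every $k$
and infinitely many $n$ we construct closed parallelizable $n$-manifolds all
of whose continuous maps to Euclidean space in codimension at most $n/4k$ have
$k$-fold points. This is within a factor of four, for large $k$, of the bound
given by general position.
\end{abstract}
\maketitle

\section{Introduction}
Let $V^n$ be a closed smooth manifold. A {\it $k$-fold point} of a map
$f:V\to\R^m$ is a point with at least $k$ preimages, and a
{\it $k$-immersion} is an immersion that has none. Salikhov \cite{Sal} asked
when a $k$-immersion exists. One has first to find an immersion, which is a
problem about the tangent bundle \cite{Hir}, and then to get rid of its
$k$-fold points. For a fixed regular homotopy class and $(k+1)(n+1)\leq km$,
he found a complete bordism obstruction to the second step, extending work of
Whitney \cite{Wh}, Haefliger \cite{Hae}, and Hatcher and Quinn \cite{HQ}. But
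if one regular homotopy class is obstructed, another may not be. How much does
the second step cost when all immersions are allowed?

Parallelizable manifolds are the test case. They immerse in $\R^{n+1}$, and
their characteristic classes vanish. For $k=2$ the question goes back to the
1960s. An old conjecture, usually attributed to Hirsch, says that a closed
parallelizable $n$-manifold embeds in codimension about $n/2$. De Sapio
\cite{DS} proved that, up to a possible exception related to the Kervaire
invariant, a $j$-connected one embeds in $\R^{2n-2j-1}$ if $j<[n/4]$. In the
other direction, Hsiang and Szczarba \cite{HS} used vector fields on spheres
to find parallelizable sphere bundles that need codimension of order
$\log n$. We know of no earlier examples that need codimension proportional
to~$n$. For larger $k$, the lower bounds for multiplicity in \cite{Ka,BK} come
from characteristic classes, and so say nothing about parallelizable
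manifolds.

In the present paper we construct an obstruction that applies to all
continuous maps at once, and we realize it on parallelizable manifolds. For
double points it reaches the conjectured bound up to an additive constant.
\begin{cor}\label{emb}
Let $n=2^s+1$, $s\geq3$. There is a closed, $(2^{s-2}+1)$-connected,
parallelizable $n$-manifold that admits no injective continuous map to
$\R^{(3n-7)/2}$.
\end{cor}
The range of Haefliger and Salikhov for $k=2$ begins at $m=(3n+3)/2$. So these
manifolds, which immerse in codimension one, still fail to embed five
dimensions below that range.
\begin{cor}\label{prime}
Let $p$ be an odd prime, $q=p^t$ with $t\geq1$, and
$n=(4p-2)q+\frac{q-1}{p-1}+1$. There is a closed connected parallelizable
$n$-manifold all of whose continuous maps to $\R^{4pq-3}$ have a $p$-fold
point. The codimension $4pq-3-n$ is at least $\frac{n}{2p+1}-5$.
\end{cor}
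\begin{cor}\label{allk}
Let $k\geq2$. For infinitely many $n$ there is a closed connected
parallelizable manifold $V^n$ such that every continuous map $V\to\R^m$ with
$m\leq n+\frac n{4k}$ has a $k$-fold point. In particular, $V$ has no
$k$-immersion in these dimensions.
\end{cor}
For comparison, a generic map of any closed $n$-manifold has no $k$-fold
points once $m>n+\frac n{k-1}$. In codimension zero the examples are explicit.
Let a generator of $\Z/p$ act on $S^{2p-3}\subset\C^{p-1}$ by
${\rm diag}(\zeta,\zeta^2,\dots,\zeta^{p-1})$, where $\zeta=e^{2\pi i/p}$, and
on $(S^2)^p$ by cyclic permutation.
\begin{cor}\label{zero}
For every odd prime $p$ the manifold
$V_p=\bigl(S^{2p-3}\times(S^2)^p\bigr)/(\Z/p)$, of dimension $n=4p-3$, is
parallelizable, and every continuous map $V_p\to\R^n$ has a $p$-fold point.
\end{cor}
Thus the least multiplicity of a map of a parallelizable $n$-manifold to
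$\R^n$ can grow linearly with~$n$. By Gromov \cite{Gr} it never grows faster.

The argument has a geometric part and a homotopy-theoretic part. In the first
we attach a number $\phi(V,x)$ to a framed manifold and a cohomology class. It
is a characteristic number of a Hopf invariant, and under suitable conditions
it vanishes if $V$ has a map without $p$-fold points. In the second we make
this number nonzero. A formula for cyclic coverings reduces that to orienting
large multiples of a representation of $\Z/p$ in a long Postnikov section of
the $p$-th smash power of $H\F_p$. The length of this section is what makes
the codimension linear in~$n$. For $p=2$ the orientation comes from a theorem
of Hill, Hopkins and Ravenel \cite{HHR}. The idea of reading information about
$H\F_2\wedge H\F_2$ from their spectrum is due to Meier, Shi and Zeng
\cite{MSZ}. For odd $p$ we construct the orientation directly.

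We do not prove the conjecture of Hirsch; we prove that it would be optimal.
For $k>2$ we determine the order of magnitude of the codimension, but not the
best constant.

\section{Simple case: double points}\label{simple}
We write $\pi^s_*$ for stable homotopy groups, $\pi^G_*$ for genuine
equivariant stable homotopy groups, and $A_{hG}$ for homotopy orbits. If $G$
has prime order and $A$ is a pointed $G$-complex, the tom Dieck splitting
\cite[Chapter V]{LMS} gives a natural short exact sequence
\begin{equation}\label{td}
0\to\pi_n^s(A_{hG})\to\pi_n^G(A)\to\pi_n^s(A^G)\to0.
\end{equation}
We regard the first group as a subgroup of the second. A {\it framed manifold}
is a closed manifold $V^n$ with a trivialization of its stable tangent bundle.
It has a fundamental class $[V]\in\pi_n^s(V_+)$.

In this section $G=\Z/2$, cohomology has coefficients in $\F_2$, and $\rho$ is
the sign representation. Denote by $a:S^0\to S^\rho$ the inclusion. For a
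space $X$, let $G$ permute the factors of $X^2$, and let $\Delta:X\to X^2$ be
the diagonal. A class $\alpha\in\pi_n^s(X_+)$ gives two elements of
$\pi_n^G(X^2_+)$. One is $\Delta_*\alpha$. The other, denoted
$a^n\alpha^{\wedge2}$, is the restriction of
$\alpha\wedge\alpha:S^{n+n\rho}\to X^2_+$ to $S^n$. Both induce $\alpha$ on
fixed points. By \eqref{td}, their difference is an element
\begin{equation*}
h(\alpha)=\Delta_*\alpha-a^n\alpha^{\wedge2}\in
\pi_n^s\bigl((X^2_+)_{hG}\bigr).
\end{equation*}
This is the geometric Hopf invariant of Crabb and Ranicki \cite{CR}. It is
natural in $X$. We write $h(V)$ for $h([V])$.

\subsection{Bordism invariant}
Let $\omega_j$ be the generator of $H^j(BG)$. For $x\in H^d(X)$, let
$P(x)\in H^{2d}((X^2)_{hG})$ be Steenrod's external square. If $V^n$ is
framed, $x\in H^d(V)$ and $2d\leq n$, put
\begin{equation*}
\phi(V,x)=\langle\omega_{n-2d}P(x),h(V)\rangle\in\F_2.
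\end{equation*}
If $x$ is pulled back along a map $V\to K$, then $\phi(V,x)$ depends only on
the framed bordism class of $V\to K$, by naturality of $h$. This number is
closely related to the quadratic form of \cite{Br} and to the operations by
which Brown and Peterson \cite{BP} detect Whitehead squares. We shall not need
these relations.
\begin{thm}\label{obs2}
Let $q=2^t\geq2$. Let $V^n$ be framed and $x\in H^d(V)$, where $n-d=3q-1$ and
$q\leq d\leq n/2$. If $\Sq^qx=0$ and $\phi(V,x)\neq0$, then every continuous
map $V\to\R^{6q-2}$ has a double point.
\end{thm}
\begin{thm}\label{ex2}
For $d=q+2$ the hypotheses of Theorem~\ref{obs2} are satisfied by a
$(d-1)$-connected parallelizable manifold.
\end{thm}

\section{General case: $p$-fold points}
Let $p$ be any prime and $G=\Z/p$, with generator $\tau$. Cohomology now has
coefficients in $\F_p$. The group acts on $X^p$ by
$\tau(x_0,\dots,x_{p-1})=(x_1,\dots,x_{p-1},x_0)$. Let $\rho$ be the reduced
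real regular representation, of dimension $p-1$, and $a:S^0\to S^\rho$ the
inclusion. As before, $\alpha\in\pi_n^s(X_+)$ has a Hopf invariant
\begin{equation*}
h(\alpha)=\Delta_*\alpha-a^n\alpha^{\wedge p}\in
\pi_n^s\bigl((X^p_+)_{hG}\bigr).
\end{equation*}

\subsection{Bordism invariant}
For odd $p$ write $H^*(BG)=\Lambda(v)\otimes\F_p[y]$ with $y=\beta v$, and put
$\omega_{2j}=y^j$, $\omega_{2j+1}=vy^j$. Let $P(x)\in H^{pd}((X^p)_{hG})$ be
the external $p$-th power of $x\in H^d(X)$ \cite[Chapter VII]{SE}. It is
natural for stable maps in $X$. For framed $V^n$ and $pd\leq n$ put
\begin{equation*}
\phi(V,x)=\langle\omega_{n-pd}P(x),h(V)\rangle\in\F_p.
\end{equation*}
This is again a bordism invariant. We denote the reduced powers by
$\mathcal P^i$; for $p=2$ this symbol means $\Sq^i$.
\begin{thm}\label{obsp}
Let $p$ be odd and $q=p^t\geq1$. Let $V^n$ be framed and $x\in H^d(V)$, where
$d$ is even, $2q\leq d\leq4q-2$ and $n-d=4q(p-1)-1$. If $\mathcal P^qx=0$ and
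$\phi(V,x)\neq0$, then every continuous map $V\to\R^{4pq-3}$ has a $p$-fold
point.
\end{thm}
\begin{thm}\label{exp}
Let $p$ be odd, $q=p^t\geq p$, and let $d$ be the least even integer greater
than $2q+\frac{q-1}{p-1}$. Then the hypotheses of Theorem~\ref{obsp} are
satisfied by a $(d-1)$-connected parallelizable manifold.
\end{thm}

\subsection{Coverings and orientations}
The next theorem expresses a difference of two values of $\phi$ as an ordinary
characteristic number. Let $\pi:\tV\to V$ be a principal $G$-covering of a
framed manifold. Give $\tV$ the induced framing, and let $\pi_!$ be the
transfer in cohomology. The equivariant map
$z\mapsto(z,\tau z,\dots,\tau^{p-1}z)$ from $\tV$ to $\tV^p$ induces a map
$j:V\to(\tV^p)_{hG}$.
\begin{thm}\label{cover}
Let $x\in H^d(\tV)$ and $pd<n$. If $p$ is odd, suppose that $d$ is even and
$n-pd\equiv-1\pmod{2(p-1)}$. Then
\begin{equation*}
\phi(V,\pi_!x)=\phi(\tV,x)-
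\bigl\langle j^*\bigl(\omega_{n-pd}P(x)\bigr),[V]\bigr\rangle.
\end{equation*}
\end{thm}
Let $H=H\F_p$ and $R=H^{\wedge p}$. We regard $R$ as a commutative ring
spectrum with $G$-action, that is, as a diagram indexed by $BG$. Denote by
$R_{<m}$ its Postnikov section with homotopy in degrees less than $m$; thus
$R_{<1}=H$. An {\it orientation of level $m$} of a representation $W$ is a map
\begin{equation*}
S^{\dim W-W}\to R_{<m}
\end{equation*}
of spectra with $G$-action which is nonzero on $\pi_0$. Orientations can be
multiplied, so if $W$ has one of level $m$, then so do its multiples. For odd
$p$, let $\lambda$ be the plane with $\tau$ acting by rotation through
$2\pi/p$.
\begin{thm}\label{orient}
{\rm(a)} If $p=2$ and $q=2^t\geq2$, then $q\rho$ has an orientation of level
$2q-2$.

{\rm(b)} If $p$ is odd and $q=p^t\geq1$, then $q\lambda$ has an orientation of
level $(2p-3)q$.
\end{thm}

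\section{Proofs of Corollaries}
We use the following criterion \cite{BrK}. A connected stably parallelizable
closed manifold $V$ of odd dimension $n$ is parallelizable if its
semicharacteristic $\sum_{i<n/2}\dim H_i(V;\F_2)$ is even.

\begin{proof}[Proof of Corollary~\ref{emb}]
Apply Theorems~\ref{ex2} and~\ref{obs2} with $q=2^{s-2}$. Then $n=4q+1$,
$d-1=q+1$ and $6q-2=(3n-7)/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{prime}]
Put $r=\frac{q-1}{p-1}$. In Theorem~\ref{exp}, $d$ is $2q+r+1$ or $2q+r+2$, so
the manifold has dimension $n-1$ or $n$. In the first case multiply it by a
circle. The product contains the original manifold, so the conclusion of
Theorem~\ref{obsp} holds for it too. The codimension is $c=2q-r-4$, and
\begin{equation*}
(2p+1)(c+5)-n=4q-(2p+2)r+2p>0,
\end{equation*}
because $(2p+2)r\leq4(p-1)r<4q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{allk}]
For $k=2$ use Corollary~\ref{emb}. For $k\geq3$, Bertrand's postulate gives a
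prime $p$ with $k\leq p\leq2k-3$. A $p$-fold point is a $k$-fold point, and
$2p+1<4k$. Now apply Corollary~\ref{prime} with $t$ large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{zero}]
The sphere $S^{2p-3}$ is the unit sphere of $\rho_\C=\rho\otimes\C$. Since
$TS^2\oplus\R$ is trivial, the tangent bundle of $V_p$ is stably the bundle
associated with $4\rho$. Comparing characters gives
$\sum(-1)^i\Lambda^i\rho_\C=(p-1)-\rho_\C$ in the representation ring. The
left side vanishes in the $K$-theory of $S(\rho_\C)/G$, where the bundle
associated with $\rho_\C$ has a nowhere zero section. So that bundle is stably
trivial, and $V_p$ is stably parallelizable.

Put $\tV=S^{2p-3}\times(S^2)^p$. As $p$ is odd, $H_*(V_p;\F_2)$ is the module
of coinvariants of $H_*(\tV;\F_2)$. Its dimension is $2N$, where
$N=2+(2^p-2)/p$ is the number of $G$-orbits of subsets of $G$. By Poincar\'e
duality the semicharacteristic is $N$, which is even. Hence $V_p$ is
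parallelizable.

Let $x\in H^2(\tV)$ be pulled back from a generator of $H^2$ of the first
sphere $S^2$. Then $\mathcal P^1x=0$, and so $\mathcal P^1\pi_!x=0$. Consider
the bundle $V_p\to S^{2p-3}/G$. The class $\omega_{2p-3}$ generates the top
cohomology of the base, and $j^*P(x)$ restricts to a generator of the top
cohomology of the fiber. So the characteristic number in Theorem~\ref{cover}
is nonzero.

The product $M=S^{2p-3}\times(S^2)^{p-1}$ embeds in $\R^{n-1}$ as a
hypersurface. Therefore $M\times D^2$ embeds in $\R^n$, and $\tV=M\times S^2$
has a map to $\R^n$ without triple points. Theorem~\ref{obsp} with $q=1$,
$d=2$ gives $\phi(\tV,x)=0$. Thus $\phi(V_p,\pi_!x)\neq0$, and the same
theorem applies to $V_p$.
\end{proof}

\section{Proofs of Theorems}
Call a $G$-spectrum {\it induced} if it has the form $G_+\wedge A$. The
following lemma is a standard nilpotence argument, cf.\ \cite{MNN}. It holds
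both for genuine $G$-spectra and for spectra with $G$-action. Let $\Theta$ be
the join of $p-1$ copies of $G$, a free $G$-complex of dimension $p-2$.
\begin{lem}\label{nil}
Suppose $K$ has a finite filtration with at most $p-1$ quotients, all induced.
Then $K\wedge\Theta_+\to K$ has a section, and $a:K\to K\wedge S^\rho$ is null.
\end{lem}
\begin{proof}
Let $T$ be the cofiber of $G_+\to S^0$. The map $A\to A\wedge T$ is null when
$A$ is induced. If $A$ is the top quotient of $K$ and $K'$ is the preceding
stage, it follows that $K\to K\wedge T$ lifts to $K'\wedge T$. By induction,
$K\to K\wedge T^{\wedge(p-1)}$ is null. Since $T^{\wedge(p-1)}$ is the cofiber
of $\Theta_+\to S^0$, this gives the section. There is an equivariant map from
$\Theta$ to the $(p-2)$-sphere $S(\rho)$, because $\Theta$ is free of
dimension $p-2$. So $a$ factors through $S^0\to T^{\wedge(p-1)}$.
\end{proof}
We also use the usual filtration of a smash power. For a cofiber sequence
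$A\to B\to B/A$, the spectrum $B^{\wedge p}$ has a $\Sigma_p$-equivariant
filtration $A^{\wedge p}=F^p\to\dots\to F^0=B^{\wedge p}$ with
\begin{equation}\label{filt}
F^i/F^{i+1}=(\Sigma_p)_+\wedge_{\Sigma_i\times\Sigma_{p-i}}
A^{\wedge i}\wedge(B/A)^{\wedge(p-i)}.
\end{equation}
For $0<i<p$ these quotients are induced as spectra with an action of the
cyclic subgroup of order $p$. So Lemma~\ref{nil} applies to $F^1/F^p$.

\begin{proof}[Proof of Theorems~\ref{obs2} and~\ref{obsp}]
Put $w=n-d+1$, and let $\kappa$ be the degree of $\mathcal P^1$. Define $b$
and $c$ by
\begin{equation*}
b=c=n-2d\quad(p=2),\qquad c=4q-d-2,\quad b=c+1\quad(p\text{ odd}).
\end{equation*}
In both cases $c\geq0$, the Euclidean space in the statement is $\R^{n+c}$,
and the hypotheses on $d$ give
\begin{equation}\label{ineq}
b(p-1)\leq n-pd,\qquad b(p-1)\leq w-1-q\kappa.
\end{equation}
Suppose that $f:V\to\R^{n+c}$ has no $p$-fold points. We shall show that
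$\phi(V,x)=0$.

Let $\nabla\subset V^p$ be the set of tuples with a repeated entry, and
$U=V^p-\nabla$. The map $f^p$, followed by the projection to $(n+c)\rho$, is
equivariant and nowhere zero on $U$. Hence the Euler class
$U_+\to S^0\to S^{(n+c)\rho}$ is equivariantly null. (For $p=2$ this is the
familiar deleted product obstruction; see \cite{Mel,Cr}.) The framing of $V$
identifies the stable tangent bundle of $V^p$ with $n+n\rho$. By equivariant
Atiyah duality \cite[Chapter III]{LMS}, the dual of $U_+$ is
$S^{-n-n\rho}\wedge V^p/\nabla$, and the dual of $U_+\to S^0$ is
$[V]^{\wedge p}$ followed by the quotient map. Therefore
\begin{equation*}
a^c\cdot a^n[V]^{\wedge p}\in\pi_n^G(V^p_+\wedge S^{c\rho})
\end{equation*}
vanishes in $\pi_n^G(V^p/\nabla\wedge S^{c\rho})$, and so comes from
$\pi_n^G(\nabla_+\wedge S^{c\rho})$.

If $p=2$, then $\nabla$ is the diagonal $\Delta(V)$. If $p$ is odd, filter
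$\nabla/\Delta(V)$ by the number $i$ of distinct entries, $2\leq i\leq p-1$.
The $i$-th quotient is a wedge indexed by the partitions of $G$ into $i$
blocks. As $p$ is prime, $G$ permutes these freely, so the quotient is
induced. By Lemma~\ref{nil}, $a$ is null on $\nabla/\Delta(V)$. In either
case, $a^b\cdot a^n[V]^{\wedge p}$ comes from the diagonal. Consequently
\begin{equation}\label{diag}
a^bh(V)=\Delta_*\xi\qquad\text{for some }\xi\in\pi_n^G(V_+\wedge S^{b\rho}).
\end{equation}
The left side vanishes on fixed points, and $\Delta$ is a homeomorphism on
fixed points. By \eqref{td}, $\xi$ lies in
$\pi_n^s\bigl(V_+\wedge(S^{b\rho})_{hG}\bigr)$, and \eqref{diag} is an
equality in the stable homotopy of homotopy orbits.

The Euler class of $\rho$ is a nonzero multiple of $\omega_{p-1}$. So $a^b$
identifies the reduced cohomology of $(S^{b\rho})_{hG}$, as a module over the
Steenrod algebra, with the ideal $\mathfrak a\subset H^*(BG)$ of elements of
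degree at least $b(p-1)$. By \eqref{ineq}, $\omega_{n-pd}\in\mathfrak a$.
Hence
\begin{equation*}
\phi(V,x)=\langle\omega_{n-pd}\,\Delta^*P(x),\xi\rangle.
\end{equation*}
By Steenrod's formula for $\Delta^*P(x)$ \cite[Chapter VII]{SE}, the class on
the right is a linear combination of the classes
\begin{equation*}
\mathcal P^ix\otimes\omega_{w-1-i\kappa},\qquad w-1-i\kappa\geq n-pd.
\end{equation*}
For odd $p$ the terms with Bocksteins drop out, since $n-pd$ is odd and
$v^2=0$.

The class $\xi$ is spherical, so it annihilates the image of every Steenrod
operation of positive degree. Let $\chi$ be the antipode of the Steenrod
algebra. Whenever $\omega_{w-1-i\kappa}\in\mathfrak a$, we get
\begin{equation}\label{move}
\langle\mathcal P^ix\otimes\omega_{w-1-i\kappa},\xi\rangle
=\langle x\otimes\chi(\mathcal P^i)\omega_{w-1-i\kappa},\xi\rangle
=\gamma_i\langle x\otimes\omega_{w-1},\xi\rangle,
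\end{equation}
where $\gamma_i\in\F_p$ is defined by
$\chi(\mathcal P^i)\omega_{w-1-i\kappa}=\gamma_i\omega_{w-1}$. Thus
$\phi(V,x)$ is a multiple of $\langle x\otimes\omega_{w-1},\xi\rangle$.

By the second inequality in \eqref{ineq}, we may take $i=q$ in \eqref{move}.
The left side is then zero. It remains to check that $\gamma_q\neq0$. Write
$y=\omega_1$ if $p=2$. Lagrange inversion of $y\mapsto y+y^p$ gives
\begin{equation*}
\chi(\mathcal P^i)y^N=(-1)^i\binom{N+pi}{i}y^{N+i(p-1)},
\end{equation*}
and for odd $p$ the positive reduced powers vanish on $v$. If $p=2$, then
$N=2q-1$ and $\gamma_q=\binom{4q-1}{q}=1$. If $p$ is odd, then $N=q(p-1)-1$,
and by Lucas' theorem
\begin{equation*}
\gamma_q=-\binom{(2p-2)q+(q-1)}{q}=-(p-2)\neq0.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cover}]
Let $t:V_+\to\tV_+$ be the stable transfer. Then $t_*[V]=[\tV]$ and
$t^*x=\pi_!x$. Its power $t^{\wedge p}$ is the equivariant transfer of the
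covering $\tV^p\to V^p$. Over the diagonal this covering restricts to the
$p$-fold fiber product
\begin{equation*}
\tV\times_V\dots\times_V\tV=\Delta(\tV)\sqcup Q,
\end{equation*}
and cyclic permutation acts freely on $Q$. Therefore
\begin{equation*}
t^{\wedge p}_*\Delta_*[V]=\Delta_*[\tV]+[Q/G],\qquad
t^{\wedge p}_*\bigl(a^n[V]^{\wedge p}\bigr)=a^n[\tV]^{\wedge p}.
\end{equation*}
Here $Q/G$ is framed as a covering of $V$, and it maps to $(\tV^p)_{hG}$ by
the inclusion of $Q$. Subtract the second equality from the first and evaluate
$\Omega=\omega_{n-pd}P(x)$. This gives
\begin{equation*}
\phi(V,\pi_!x)=\phi(\tV,x)+\langle\Omega,[Q/G]\rangle.
\end{equation*}

The fiber of $Q\to V$ is the set of nonconstant functions $\theta:G\to G$.
Cyclic permutation translates the argument, and the structure group of the
covering translates the value. Accordingly $Q$ is a disjoint union of pieces
indexed by the orbits of $G\times G$ on this set. A free orbit gives a piece
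$G\times\tV$. On its quotient $\omega_{n-pd}$ vanishes, since it has positive
degree.

A nonconstant function has a nontrivial stabilizer exactly when
$\theta(i+1)=\theta(i)+r$ for some $r\neq0$. These functions form $p-1$
orbits. The piece for $r$ is the image of
$z\mapsto(z,\tau^rz,\tau^{2r}z,\dots)$, and its quotient is $V$. For $r=1$ we
get the map $j$. The other maps differ from $j$ by the permutations
$i\mapsto ri$ of the coordinates, which normalize $G$. These permutations fix
$\Omega$. Indeed, for even $d$ the class $P(x)$ is restricted from $\Sigma_p$,
and $\omega_{n-pd}=vy^{l(p-1)-1}$ for some $l$, so it is fixed by
$\F_p^\times$. Hence
$\langle\Omega,[Q/G]\rangle=(p-1)\langle j^*\Omega,[V]\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{orient}(a)]
Let $C_2\subset C_4$ be the cyclic groups of orders $2$ and $4$. Identify $G$
with $C_4/C_2$, so that $\rho$ becomes the sign representation of $C_4$. Let
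$\Xi=MU^{((C_4))}$ be the norm of the Real bordism spectrum from $C_2$ to
$C_4$, with slice tower $P^j\Xi$. We use three facts from \cite{HHR}.
\begin{itemize}
\item The bottom slice is $P^0\Xi=H\underline\Z$. There is an orientation
class $u:S^{2-2\rho}\to H\underline\Z$ which restricts to the unit on $C_2$.
\item By the Slice Differentials Theorem \cite[Theorem 9.9]{HHR}, the
differentials $d_i(u^{q/2})$ vanish for $i<1+4(q-1)$. That is, $u^{q/2}$ lifts
to a map $S^{q-q\rho}\to P^{4q-5}\Xi$.
\item The fiber of $\Xi\to P^{j-1}\Xi$ is built by colimits and extensions from
slice cells of dimension at least $j$. These are induced from
$\Sigma^{-\epsilon}S^{l\varrho}$, where $\varrho$ is the regular
representation of a subgroup $K$, $\epsilon\in\{0,1\}$, and
$l|K|-\epsilon\geq j$.
\end{itemize}
Apply the geometric fixed point functor $\Phi$ for the subgroup $C_2$, keeping
the residual action of $G$. It preserves $S^{q-q\rho}$. It takes $\Xi$ to
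$MO\wedge MO$ with the action permuting the factors, because geometric fixed
points commute with the norm; see \cite{MSZ}.

A slice cell as above is sent to a point if $K$ is trivial, and otherwise to a
wedge of spheres of dimension $l|K|/2-\epsilon$. For even $j$ this dimension
is at least $j/2$. Taking $j=4q-4$, we see that
$\Phi\Xi\to\Phi P^{4q-5}\Xi$ is an isomorphism on homotopy groups in degrees
less than $2q-2$. So the map $MO\wedge MO\to R\to R_{<2q-2}$ given by the Thom
class factors equivariantly through $\Phi P^{4q-5}\Xi$. We obtain
\begin{equation*}
S^{q-q\rho}\to\Phi P^{4q-5}\Xi\to R_{<2q-2}.
\end{equation*}
The second map is an isomorphism on $\pi_0=\F_2$. The first is nonzero on
$\pi_0$, since its projection to $\pi_0\Phi H\underline\Z=\F_2$ is the unit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{orient}(b)]
The Postnikov section of the $p$-local sphere in degrees less than $2p-3$ is
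$H\Z_{(p)}$, and $\lambda$ is an oriented representation. This proves the case
$q=1$. Suppose that $u:M\to R_{<m}$ is an orientation, where
$M=S^{2q-q\lambda}$ and $m\geq1$. We shall show that its $p$-th power lifts to
$R_{<pm}$. The theorem then follows by induction.

Let $I$ be the fiber of $R\to R_{<m}$, and $J$ the fiber of
$R_{<pm}\to R_{<m}$. The obstruction to the lift is an element $o\in\pi_0\cJ$,
where $\cJ=\map_G(M^{\wedge p},\Sigma J)$ is the spectrum of equivariant maps.

First we check that $p\cdot\pi_0\cJ=0$. The $p$-th smash power of the degree
$p$ map of the sphere is the element of the Burnside ring of $G$ given by the
$G$-set $\{1,\dots,p\}^p$, namely $p+(p^{p-1}-1)[G]$. It maps to zero in
$\pi_0R^{hG}$, since $p=0$ in $\pi_0H$. Hence it acts trivially on the
$R^{hG}$-module $\cJ$. The element $[G]$ acts on $\pi_0\cJ$ as restriction to
the trivial group followed by transfer. This factors through $\pi_{-1}J=0$. So
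$p$ acts as zero.

It remains to show that $o$ is divisible by $p$. For this we use the action of
$\Sigma_p$ on $p$-th smash powers, which commutes with the action of $G$. The
multiplication $R^{\wedge p}\to R_{<pm}$ is $\Sigma_p$-invariant. It is
uniquely null on $I^{\wedge p}$, which has no homotopy below degree $pm$. With
the filtration \eqref{filt} for $I\to R$, put $K=F^1/F^p$. We get a
$\Sigma_p$-equivariant map of cofiber sequences
\begin{equation*}
\bigl(K\to R^{\wedge p}/I^{\wedge p}\to(R_{<m})^{\wedge p}\bigr)
\longrightarrow\bigl(J\to R_{<pm}\to R_{<m}\bigr),
\end{equation*}
with $\Sigma_p$ acting trivially on the second. Put
$\cK=\map_G(M^{\wedge p},\Sigma K)$. Both $\cK$ and $\cJ$ are $p$-local
spectra with $\Sigma_p$-action. The composite of $u^{\wedge p}$ with the
connecting map $(R_{<m})^{\wedge p}\to\Sigma K$ is a class in
$\pi_0\cK^{h\Sigma_p}$ whose image in $\pi_0\cJ$ is $o$.

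By \eqref{filt}, $\cK$ has a filtration with $p-1$ quotients, each induced
from a subgroup of order prime to $p$. So the norm map
$\cK_{h\Sigma_p}\to\cK^{h\Sigma_p}$ is an equivalence. Thus $o$ is the
transfer of a class $o'\in\pi_0\cJ_{h\Sigma_p}$ which comes from
$\pi_0\cK_{h\Sigma_p}$. Let $C\subset\Sigma_p$ be cyclic of order $p$. Its
index is prime to $p$, so $o'$ comes from $\pi_0\cK_{hC}$. By Lemma~\ref{nil},
applied to $C$, it even comes from $\pi_0(\cK\wedge\Theta_+)_{hC}$. Therefore
$o'$ has filtration at most $p-2$ in the spectral sequence
\begin{equation*}
H_i(\Sigma_p;\pi_j\cJ)\Longrightarrow\pi_{i+j}\cJ_{h\Sigma_p}.
\end{equation*}
The group $\Sigma_p$ acts trivially on $\pi_*\cJ$. Indeed, $M$ is the sphere
of a virtual complex representation, and permutation matrices lie in the
connected group $U(p)$. With trivial $p$-local coefficients,
$H_i(\Sigma_p)=0$ for $0<i<2p-3$. So $o'$ is the image of some
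$o''\in\pi_0\cJ$. Its transfer is $o=p!\,o''=0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{ex2} and~\ref{exp}]
Choose a representation $W$, of dimension $w$, and integers $m$, $d_0$, $D$ as
follows.
\begin{equation*}
\begin{array}{c|ccccc}
&W&w&m&d_0&D\\ \hline
p=2&3q\rho&3q&2q-2&q+1&q-1\\[2pt]
p\text{ odd}&2q(p-1)\lambda&4q(p-1)&(2p-3)q&2q+\frac{q-1}{p-1}&2q-1
\end{array}
\end{equation*}
In both cases $d>d_0>D$ and $n=w-1+d$. Also
\begin{equation}\label{num}
w-1=m+d_0(p-1),\qquad p(D+1)>m,\qquad n-pd=w-1-d(p-1)>0.
\end{equation}
For odd $p$ the last inequality, and the bounds on $d$ in Theorem~\ref{obsp},
follow from $2q<d\leq d_0+2\leq4q-2$.

The action of $G$ on the sphere $S(W)$ is free. The quotient is a closed
$(w-1)$-manifold with stable normal bundle $w-W$, and its fundamental class
generates $H_{w-1}(BG)$. The Pontryagin--Thom construction gives a class in
$\pi_{w-1}(S^{w-W})_{hG}$. By Theorem~\ref{orient}, $W$ has an orientation of
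level $m$. Applying it, we get
\begin{equation*}
z\in\pi_{w-1}(R_{<m})_{hG}
\end{equation*}
with nonzero image in $\pi_{w-1}H_{hG}=H_{w-1}(BG)$. Multiplication by $a$
acts on this homology as the cap product with the Euler class of $\rho$. So
for $i\leq d$ the class $a^iz$ has nonzero image in
\begin{equation*}
\pi_{w-1}(H\wedge S^{i\rho})_{hG}=H_{w-1-i(p-1)}(BG).
\end{equation*}

The fiber of $(R\wedge S^{d_0\rho})_{hG}\to(R_{<m}\wedge S^{d_0\rho})_{hG}$
has no homotopy below degree $m+d_0(p-1)=w-1$. Hence $a^{d_0}z$ lifts to a
class $z_0\in\pi_{w-1}(R\wedge S^{d_0\rho})_{hG}$.

Give $H$ a cell structure of finite type with cells in nonnegative dimensions,
and let $E$ be its $D$-skeleton. Use the filtration \eqref{filt} for $E\to H$.
The spectrum $(H/E)^{\wedge p}$ has no homotopy below degree $p(D+1)$. By
\eqref{num}, $z_0$ comes from $\pi_{w-1}(F^1\wedge S^{d_0\rho})_{hG}$. By
Lemma~\ref{nil}, $a$ is null on $F^1/F^p$. Since $d>d_0$, the class
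$a^{d-d_0}z_0$ therefore lifts to
\begin{equation*}
z_1\in\pi_{w-1}(E^{\wedge p}\wedge S^{d\rho})_{hG}
=\pi_n\bigl((\Sigma^dE)^{\wedge p}\bigr)_{hG}.
\end{equation*}

The cells of $\Sigma^dE$ have dimensions between $d$ and $d+D\leq2d-1$. By the
Freudenthal theorem, $\Sigma^dE$ is the suspension spectrum of a finite
pointed complex $X$ of dimension at most $d+D$. Let $x_0\in H^d(X)$ be the
class given by $E\to H$. Then $\mathcal P^qx_0=0$, because $\mathcal P^q$ has
degree greater than $D$. The class $P(x_0)$ is defined by the map
$E^{\wedge p}\to R\to H$ and the Thom class of $d\rho$. So by construction
\begin{equation*}
\langle\omega_{n-pd}P(x_0),z_1\rangle\neq0.
\end{equation*}

Stably $X$ is a retract of $X_+$. Hence $z_1$ lifts to
$\pi_n^s((X^p_+)_{hG})$, and is represented by a framed manifold $V^n$ with a
map to $(X^p)_{hG}$. Such a map amounts to a principal $G$-covering
$\pi:\tV\to V$ and a map $g:\tV\to X$. Put $x=g^*x_0$. The characteristic
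number in Theorem~\ref{cover} is $\langle\omega_{n-pd}P(x_0),z_1\rangle$,
which is nonzero. For odd $p$ the congruence required there holds by
\eqref{num}, as $d$ is even. So at least one of $\phi(\tV,x)$ and
$\phi(V,\pi_!x)$ is nonzero. Both $x$ and $\pi_!x$ are annihilated by
$\mathcal P^q$. Renaming, we have a framed manifold $V^n$ and a class
$x\in H^d(V)$ with $\mathcal P^qx=0$ and $\phi(V,x)\neq0$.

Finally we improve $V$ by surgery. Let $K$ be the homotopy fiber of the map of
Eilenberg--Mac\,Lane spaces that represents $\mathcal P^q$ on classes of
degree $d$. It is $(d-1)$-connected, and $x$ is pulled back along a map
$V\to K$. The dimension $n$ is odd, and $d-1<(n-1)/2$. Framed surgery below
the middle dimension \cite{KM} makes $V$ $(d-1)$-connected without changing
the framed bordism class of $V\to K$. This preserves both conditions on $x$.
If the semicharacteristic is now odd, take the connected sum with
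$S^{(n-1)/2}\times S^{(n+1)/2}$, framed as a boundary and mapped to a point of
$K$. This changes neither the bordism class nor the property of being
$(d-1)$-connected, and it makes the semicharacteristic even. The resulting
manifold is parallelizable.
\end{proof}

\end{document}
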